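# Generic Cantor spectrum for limit-periodic Schrödinger operators on ℤ² and ℤ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every periodic potential on $\mathbb Z^2$ or $\mathbb Z^3$ can be uniformly approximated by periodic potentials whose spectral bands are pairwise disjoint and exponentially narrow. Consequently, a generic limit-periodic Schrödinger operator in these dimensions has a Cantor spectrum of Hausdorff dimension zero, with all gaps open. No separability or large coupling is assumed.

## 1. Introduction

For bounded $V:\mathbb Z^d\to\mathbb R$, let
$$(H_Vu)(x)=\sum_{|y-x|=1}u(y)+V(x)u(x).$$
A potential is *limit-periodic* if it is a uniform limit of periodic ones.

**Previous results.** In one dimension, Cantor spectrum for limit-periodic potentials and its genericity go back to Moser [Mo] and Avron–Simon [AS]. Avila [A] proved generic zero measure and zero Hausdorff dimension, and Damanik–Gan [DG] proved generic singular continuity. Avila, Bochi and Damanik [ABD] proved that generically all gaps are open, over a large class of strictly ergodic systems.

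For $d\ge2$, bands overlap and the one-dimensional arguments fail; see [DF]. A potential that is sufficiently small in terms of its period opens at most one gap (Krüger [Kr], Embree–Fillman [EF], Han–Jitomirskaya [HJ]). Cantor spectrum is known in two kinds of situations.

- **Separable potentials.** Damanik–Fillman–Gorodetski [DFG] constructed limit-periodic examples, and Helffer–Liu–Qu–Zhou [HLQZ] quasi-periodic ones.
- **Large coupling.** Pöschel [P] constructed limit-periodic examples. Kachkovskiy–Parnovski–Shterenberg [KPS] recently proved generic Cantor spectrum, with all gaps open, for discontinuous monotone quasi-periodic potentials.

To my knowledge, it was not known for any $d\ge2$ whether Cantor spectrum is dense among limit-periodic potentials. We settle this for $d=2,3$.

**Theorem 1.** *Let $d\in\{2,3\}$, let $V$ be $p\mathbb Z^d$-periodic, and let $\varepsilon>0$. There is $c>0$ such that, for every sufficiently large multiple $N$ of $p$, there is an $N\mathbb Z^d$-periodic $V'$ with $\|V'-V\|_\infty<\varepsilon$ for which $\sigma(H_{V'})$ consists of $N^d$ pairwise disjoint intervals of length at most $e^{-cN}$.*

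Let $N_1<N_2<\cdots$ with $N_j\mid N_{j+1}$. Let $\mathcal L$ be the uniform closure of the potentials that are $N_j\mathbb Z^d$-periodic for some $j$. The choice $N_j=j!$ gives all limit-periodic potentials.

**Theorem 2.** *Let $d\in\{2,3\}$. For $V$ in a dense $G_\delta$ subset of $\mathcal L$:*

1. *$\sigma(H_V)$ is a Cantor set of lower box dimension zero, hence of zero Hausdorff dimension and zero measure.*
2. *The values of the integrated density of states in the gaps are exactly the numbers $m/N_j^d\in(0,1)$, $m\in\mathbb Z$.*
3. *$H_V$ has purely singular continuous spectrum.*

We do not treat $d\ge4$ or continuum operators.

**Method.** Our gap-opening step resembles that of [ABD]. There, a cocycle is first perturbed to be conjugate to a constant rotation, and a much smaller perturbation then opens the gap. Here we first make the Fermi surface almost flat, and then remove it by a much smaller resonant perturbation, as in the Peierls instability (§5).

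One idea of [ABD] is to arrange that only boundedly many constraints meet at any point, and then to induct over strata and faces of cubes. We use it to pass from gaps at finitely many parameters to confinement at all parameters (§7).

We also use Avila's concatenation of periodic potentials [A]. Section 3 plays the role of a decorrelation estimate, as in Klopp [Kl]. In dimension three, Chern numbers obstruct the construction. We remove them in §8 by a version of the coupled-wire construction [KML].

## 2. Conventions and standard tools

Throughout, $d\in\{2,3\}$, $\mathbb T=\mathbb R/2\pi\mathbb Z$, and all periods are taken to be at least 3. An operator is *gapped* if it is invertible.

If $V$ has period $p$ in $x_j$, we may impose $u(x+pe_j)=e^{i\theta}u(x)$. That coordinate becomes a *cycle* with *twist* $\theta$. The spectrum is the union of the spectra of these Bloch fibres. Complex conjugation reverses all twists.

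We use the fundamental domain $0\le x_j<p$. The phase then sits on the bonds crossing one cut, and $\|\partial_\theta H\|=1$. Conjugation by a unimodular function moves the phase to any other cut.

Besides analytic perturbation theory, we use the following results.

- **Minami's estimate** ([Mi]; [GV] for complex matrices). Add independent variables, uniform on $[-\rho,\rho]$, to the diagonal of a Hermitian $m\times m$ matrix. The probability of at least two eigenvalues in an interval $I$ is at most $C(m|I|/\rho)^2$.
- **Łojasiewicz's inequality** [BCR]. If $f,g$ are continuous semialgebraic functions on a compact semialgebraic set, and $f=0$ implies $g=0$, then $|g|^C\le C|f|$ for some $C$.
- **Bulk–edge correspondence** [Hat, GP, Hay]. Let $H$ be a gapped, periodic, finite-range self-adjoint operator on $\ell^2(\mathbb Z^2;\mathbb C^m)$. The spectral flow of the Bloch fibres of its restriction to a coordinate half-plane is, up to sign, the Chern number of its bundle of negative Bloch eigenspaces.

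**Lemma 2.1.** *Let $H$ be a Schrödinger operator on a product of lines and cycles, with $\|H-E\|\le A$ and $\operatorname{dist}(E,\sigma(H))\ge\delta$. If $Hu=Eu$ on the $R$-neighbourhood $S_R$ of a set $S$, then*
$$\|1_Su\|\le Ce^{-cR}\|1_{S_R}u\|,$$
*where $c,C>0$ depend only on $A,\delta$.*

*Proof.* On $S$ we have $u=\big(1-(H-E)^2/A^2\big)^{\lfloor R/2\rfloor}1_{S_R}u$. ∎

**Walls and flatness.** Let $X=\mathbb Z^n\times Y$, where $Y$ is a product of $d-n$ fixed cycles. We consider uniformly bounded sequences $V_N$ on $X$, with period $N$ in $x_1,\dots,x_n$. Twisting these coordinates by $\phi\in\mathbb T^n$ gives matrices on $\Lambda=[0,N)^n\times Y$. The operators also depend on a parameter, either a twist in $Y$ or an energy that is subtracted.

The integer $N$ is always large, and $c,C>0$ do not depend on it. We write $O^*(b)$ for $O(N^Cb)$.

The sequence *has walls* if there are $c,\delta>0$ with the following property. For each parameter value there are hyperplanes $x_i=s_i$, $1\le i\le n$, such that on the ball of radius $cN$ about any of their sites, the operator agrees with a Schrödinger operator on $X$ of bounded norm with no spectrum in $[-\delta,\delta]$. Walls survive perturbations of a sufficiently small fixed size.

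The sequence is *flat on an interval $I$* if, for every $\phi$ and every parameter value, each unit eigenvector with eigenvalue in $I$ has norm $O(e^{-cN})$ next to some $n$ cuts, one in each direction.

By Lemma 2.1, walls imply flatness on a fixed interval around 0. Moving the phases to the cuts and using the Hellmann–Feynman formula gives:

> **(F)** If $V_N$ is flat on $[-t,t]$, with $t\ge N^{-C}$, then every ordered eigenvalue that enters $[-t/2,t/2]$ varies by $O(e^{-cN})$ as $\phi$ varies.

**Laminates.** Let $U_1,\dots,U_m$ be periodic, and let $L$ be an even multiple of their $x_1$-periods. Their *laminate* equals $U_j$ on $(j-1)L\le x_1<jL$ and has period $mL$ in $x_1$.

## 3. Independence of squares of solutions

Let $1\le n<d$ and $B_h=[-h,h]^n\times Y$. A *local solution* is a function on $B_{\ell+1}$ that solves $H_Vu=0$ on $B_\ell$, for some twist $k\in\mathbb T^{d-n}$.

**Lemma 3.1.** *There is $\ell=\ell(X)$ such that every potential on $B_\ell$ with values algebraically independent over $\mathbb Q$ has a neighbourhood on which the following hold, with a uniform $C$.*

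*(A) Suppose all cycles have the same length $p$. Let $u_1,\dots,u_J$, $J\le4$, be local solutions bounded by 1, with $\operatorname{dist}(k_i,\pm k_j)\ge t$ for $i\ne j$, where $t\le1$. For any choice of signs,*
$$\max_{B_\ell}\Big|\sum_j\pm|u_j|^2\Big|\ge C^{-1}\Big(t\max_j\max_{B_0}|u_j|\Big)^C.$$

*(B) If $n=1$, any two local solutions satisfy*
$$\max_{B_\ell}|u_1u_2|\ge C^{-1}\max_{B_\ell}|u_1|\,\max_{B_\ell}|u_2|.$$

*Proof.* It suffices to prove two qualitative statements for algebraically independent potentials.

- (A₀) If $k_i\ne\pm k_j$ for $i\neq j$ and $\sum\pm|u_j|^2=0$ on $B_\ell$, then all $u_j$ vanish on $B_0$.
- (B₀) If $n=1$ and $u_1u_2=0$ on $B_\ell$, then $u_1$ or $u_2$ vanishes on $B_\ell$.

Indeed, the potentials violating these statements form a semialgebraic set defined over $\mathbb Q$, by Tarski–Seidenberg. Its boundary lies in the zero set of a nonzero rational polynomial. So the statements hold on a closed ball around our potential. Then (B) follows by compactness. Part (A) follows from Łojasiewicz's inequality, with the potential, the solutions and the phases $\zeta_j=e^{ik_j}$ as variables, and with
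$$g=\max_j\max_{B_0}|u_j|\prod_{i<j}|\zeta_i-\zeta_j|\,|\zeta_i-\bar\zeta_j|.$$

*Step 1: response coefficients.* Regard $x_1$ as time and solve forward from fixed Cauchy data. The solution is affine in each value of the potential.

For a constant potential $\lambda$, adding $\tau$ at a site $z$ changes $u(z+(l+1,y))$ by $-\tau u(z)g_k(l+1,y)$, where
$$g_k(l+1,y)=\sum_m e^{im\cdot k}G_l(y-pm).$$
Here $pm$ runs over the period lattice of $Y$. The function $G_l$ is the kernel of a monic polynomial of degree $l$ in $-\lambda-\Delta'$, where $\Delta'$ is the adjacency operator of $\mathbb Z^{d-1}$. It is supported in $|y|_1\le l$. For $|y|_1=l$ it is, up to sign, the number of shortest paths from 0 to $y$.

Now add variables $\tau_i$ at sites $z^0,\dots,z^{m-1}$ with increasing times. For a later site $z^m$, the coefficient of $\tau_0\cdots\tau_{m-1}$ in $u(z^m)$ is
$$\pm u(z^0)\prod_i g_k(z^{i+1}-z^i).\tag{3.1}$$

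For a cyclic direction $e_j$ we have $|g_k(1,0)|=|g_k(2,e_j)|=1$. If all cycles have length $p$, then
$$g_k(p,e_j)=\alpha\pm e^{ik^{(j)}},$$
where $k^{(j)}$ is the twist in $x_j$, and $\alpha$ is real and nonzero for large $\lambda$. If there are two cycles, then also
$$g_k(p+1,e_2+e_3)=\alpha'\pm p\big(e^{ik^{(2)}}+e^{ik^{(3)}}\big),\qquad\alpha'\in\mathbb R.$$
The squared moduli of these displayed quantities determine each $\cos k^{(j)}$ and $\cos(k^{(2)}-k^{(3)})$. Hence they determine $k$ up to sign.

*Step 2: few sites are exceptional.* Let $S$ be the union of the supports of the $u_j$. For $1\le h\le\ell$, let $s_h$ be the number of points of $S$ in the shell $B_{h+1}\setminus B_{h-1}$. Let $\mathbb F$ be the field generated by the twist phases and by the values of $u_j,\bar u_j$ on this shell. Its transcendence degree is at most $8s_h+8$.

Order $B_h$ by nondecreasing time. Call $y$ *exceptional* if $V(y)$ is algebraic over the field generated by $\mathbb F$ and the preceding values of $V$. There are at most $8s_h+8$ exceptional sites.

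For $x\in B_h$, the numbers $u_j(x),\bar u_j(x)$ lie in the field generated by $\mathbb F$ and the $V(y)$ with $y\in B_h$, $y_1<x_1$. So the values of $V$ at nonexceptional sites with time $\ge T$ are algebraically independent over the twist phases and the Cauchy data at times $T-1,T$.

*Step 3: proof of (A₀).* Put $R=6(p+1)$. Suppose that $z\in B_{h-R}$ has no exceptional site within distance $R$.

The relations $\sum\pm|u_j(x)|^2=0$, for $x_1\ge z_1$ and $|x-z|\le R/2$, are then polynomial identities in the values of $V$ at times $\ge z_1$. We may therefore substitute the potentials of Step 1, with $z^0=z$ and $m\le3$. The coefficient of $\prod\tau_i^2$ gives
$$\sum_j\pm|u_j(z)|^2\prod_{i<m}|g_{k_j}(z^{i+1}-z^i)|^2=0,\qquad 0\le m\le3.$$
The functions $|g_k|^2$ displayed in Step 1 separate the $k_j$. Lagrange interpolation gives $u_j(z)=0$ for all $j$.

Thus $|S\cap B_{h-R}|\le C(s_h+1)$. If $S$ meets $B_0$, then $s_h\ge1$, since the shell determines the solution. It follows that
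$$|S\cap B_{h+1}|\ge(1+c)\,|S\cap B_{h-R}|\qquad(R\le h\le\ell).$$
For large $\ell$ this contradicts the polynomial growth of $|B_h|$.

*Step 4: proof of (B₀).* Now $s_\ell\le4|Y|$. So for large $\ell$ there is a long stretch of times with no exceptional site. A nonzero solution is nonzero at some site $z^0$ in the first two layers of this stretch.

Steps $(1,0)$ and $(2,e_j)$ lead from $z^0$ to every site of a sufficiently late layer. By (3.1), the value there is a nonzero polynomial in algebraically independent variables, so it is nonzero. Two nonzero solutions therefore overlap. ∎

Call $V_N$ *nondegenerate* if (A) and (B) hold on all translates of $B_\ell$, with one constant, for all potentials within a fixed distance of $V_N$.

**If the $V_N$ take values in a fixed finite set, a perturbation of arbitrarily small fixed size makes them nondegenerate.** To see this, colour $(\mathbb Z/N)^n\times Y$ with boundedly many colours so that no translate of $B_\ell$ repeats a colour. Add to each colour class a small constant, the constants being algebraically independent over the values of $V_N$. Only finitely many patterns occur on boxes, and Lemma 3.1 applies to each.

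## 4. Opening a gap with one periodic direction

**Lemma 4.1.** *Let $H$ be a Schrödinger operator on $\mathbb Z\times Z$, periodic in the first variable, where $Z$ is a product of $d-1$ lines or twisted cycles. Suppose its Bloch fibres $H(k)$ are Fredholm, and that either*

*(a) $Z$ has no cyclic factor, or*

*(b) $Z$ has at most one line factor and the loop $H(k)$ has zero spectral flow.*

*Then $H+W$ is gapped for some arbitrarily small periodic potential $W$ supported in $\mathbb Z\times(\text{a finite set})$.*

The hypotheses always hold if $Z$ is finite.

*Proof.* Let $\varepsilon$ be smaller than the distance from 0 to the essential spectra of the fibres. At first allow all periodic $W$ with $\|W\|<\varepsilon$, of any period and support.

Call $W$ *transversal* if every analytic eigenvalue branch of $(H+W)(k)$ has nonzero derivative at its zeros. All but finitely many small constant shifts of any $W$ are transversal. For transversal $W$, the number
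$$\nu(W)=\sum_k\dim\ker(H+W)(k)$$
is finite and unchanged when the period is replaced by a multiple.

Near each zero $k$, take the Schur complement onto the kernel. Its determinant is holomorphic and vanishes to order $\dim\ker$. By Rouché's theorem, sufficiently small perturbations of a fixed period do not increase $\nu$. They decrease it if a zero leaves the real axis.

Choose a transversal $W$ minimizing $\nu$, and suppose $\nu>0$.

In case (b), we first arrange that any two Bloch solutions at an energy near 0 have intersecting supports. Apply Lemma 3.1(B), taking as time the line factor of $Z$ if there is one. Otherwise take the periodic direction, after multiplying the period. This requires an arbitrarily small perturbation of fixed period, so $W$ remains a minimizer.

For small $E$, the branches take the value $E$ at analytic points $k_a(E)$, $1\le a\le\nu$. They have analytic eigenvectors $u_a$ and velocities $v_a=1/k_a'$. Restrict $E$ to an interval on which the order of the $k_a'$ is fixed, and on which each relation $k_a-k_b=k_c-k_e$ in $\mathbb T$ holds always or never.

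Choose $a$ with $k_a'$ maximal and $b$ with $k_b'$ minimal. The spectral flow vanishes (in case (a), by conjugation), so $k_a'>0>k_b'$.

We may assume $u_a(y)u_b(y)\ne0$ at some site $y$. In case (b) this has been arranged. In case (a), $\bar u_a$ is a combination of eigenvectors of velocity $-v_a$, and one of them serves as $u_b$. Now move $E$ slightly so that $q=k_a-k_b\in2\pi\mathbb Q$ and $2q\ne0$ in $\mathbb T$. Absorb $E$ into $W$.

Add the potential $2\eta\cos(ql)$ at the $l$-th translate of $y$. For the enlarged period, the Schur complement at $k_a+\eta\xi$ is
$$\eta(\xi\mathsf v+\mathsf b)+O(\eta^2).$$
Here $\mathsf v$ is the diagonal matrix of velocities, $\mathsf b$ is Hermitian, and $\mathsf b_{ab}\ne0$.

If $\mathsf b_{ce}\ne0$, then $k_c-k_e=\pm(k_a-k_b)$. This relation holds identically in $E$. Differentiating it and using extremality gives $v_cv_e<0$. Hence
$$\operatorname{tr}\big((\mathsf v^{-1}\mathsf b)^2\big)=\sum_{c,e}\frac{|\mathsf b_{ce}|^2}{v_cv_e}<0.$$
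So $\det(\xi\mathsf v+\mathsf b)$ has a nonreal root, and for small $\eta$ a zero leaves the real axis. After a further small shift, this contradicts minimality. Thus $\nu=0$, and $H+W$ is gapped.

Finally, let $W_R$ be the truncations of $W$ to an exhaustion of $Z$ by finite sets. Suppose $(H+W_R)(k_R)u_R=0$ with $\|u_R\|=1$ along a sequence $R\to\infty$. Since $\|H(k_R)u_R\|<\varepsilon$, the $u_R$ cannot tend weakly to zero. A nonzero weak limit is a null vector of a fibre of $H+W$, which is impossible. So $H+W_R$ is gapped for large $R$. ∎

## 5. Removing a flat Fermi surface

In this section $1\le n<d$ and all cycles have length $p$. The coordinate $x_{n+1}$ has twist $\theta\in\mathbb T$. If $(d,n)=(3,1)$, the twist $\omega$ of $x_3$ is restricted to a fixed finite set $\Omega=-\Omega$. If $n=d-1$, put $\Omega=\{0\}$. Write $k=(\theta,\omega)$, and let $H(\phi,k)$ be the Bloch matrix.

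We call $V_N$ *$t$-regular* if each $H(0,k)$ has at most one eigenvalue in $[-t,t]$, counted with multiplicity, and that eigenvalue satisfies $|\partial_\theta\lambda|\ge t$. *Regular* means $t$-regular for some $t\ge N^{-C}$. We can always decrease $t$, and we assume $t\le1/N$.

A *Fermi point* is a point $a=(\theta_a,\omega_a)$ where $H(0,a)$ is singular. It has a unit null vector $u_a$ and a velocity $v_a=\partial_\theta\lambda$. We have $|u_{-a}|=|u_a|$ and $v_{-a}=-v_a$, so $a\ne-a$.

On each circle $\mathbb T\times\{\omega\}$ there are at most $2|\Lambda|$ Fermi points. They are at least $t$ apart, and half of them have positive velocity. If $D(k)$ is the distance from $k$ to the Fermi points on its circle, then
$$\operatorname{dist}\big(0,\sigma(H(0,k))\big)\ge t\min\{1,D(k)\}.\tag{5.1}$$

We call $V_N$ *nonresonant* if every combination
$$\Gamma=\sum_{j=1}^Jm_j\theta_{a_j},\qquad 1\le J\le4,\quad m_j\in\mathbb Z,\quad 1\le|m_j|\le4,$$
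with $a_i\ne\pm a_j$ for $i\ne j$, is at distance at least $N^{-C}$ from $2\pi\mathbb Z$.

**Lemma 5.1.** *Let $V_N$ be nondegenerate and let $\rho\ge N^{-C}$. A perturbation of size at most $\rho$, with the same periods, makes it regular and nonresonant.*

*Proof.* We may assume $\rho\le1/N$. We make three perturbations, each of size at most $\rho/3$.

Let $\tau=c\rho^2/|\Lambda|^2$ with $c$ small. Apply Minami's estimate to $[-2\tau,2\tau]$ at a grid of values of $k$ of mesh $\tau$. The total probability is at most $C\tau|\Lambda|^2/\rho^2<1$. So we can arrange that every $H(0,k)$ has at most one eigenvalue $\lambda$ in $[-\tau,\tau]$.

Where $|\lambda|\le\tau/2$, we have $|\lambda''|\le C/\tau$. Divide the circles into arcs of length about $\tau^3$. On an arc containing a point with $|\lambda|\le\tau/3$ and $|\lambda'|\le\tau^2$, the range of $\lambda$ has length $O(\tau^5)$. The $\tau^5$-neighbourhoods of these ranges have total length $O(\tau^2)$. Subtract a constant in $[0,\tau/4]$ lying outside them. The potential is now $t$-regular with $t=\tau^5$.

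Perturbations of size at most $t^3$ keep it $t/2$-regular. Under them, the Fermi points move smoothly, with second derivatives $O^*(1)$, and
$$\frac{\partial\Gamma}{\partial V(x)}=-\sum_j\frac{m_j}{v_{a_j}}|u_{a_j}(x)|^2.$$
Apply Lemma 3.1(A) to the periodic extensions of $|m_j/v_{a_j}|^{1/2}u_{a_j}$. Normalize by their largest value, and centre the box where it is attained. This shows that each $\Gamma$ has a partial derivative of modulus at least $N^{-C}$.

These bounds persist on a cube of potentials of side $N^{-C'}$. By Fubini's theorem, the proportion of the cube where $\operatorname{dist}(\Gamma,2\pi\mathbb Z)<\gamma$ is $O^*(\gamma)$. There are $O^*(1)$ combinations $\Gamma$, so a sufficiently small power $\gamma$ of $1/N$ works for all of them. ∎

A *matching* is an involution $\iota$ of the Fermi points that preserves each circle, reverses the sign of the velocity, and commutes with $a\mapsto-a$. We require sites $y_a=y_{\iota a}=y_{-a}\in\Lambda$ with
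$$|u_a(y_a)u_{\iota a}(y_a)|\ge e^{-C\sqrt N}.\tag{5.2}$$
On a circle with $\omega=-\omega$ we always take $\iota a=-a$, with $y_a$ a maximum point of $|u_a|$. Put
$$\eta=e^{-N^{3/4}},\qquad r=\eta^{2/3}.$$

**Proposition 5.2.** *Let $V_N$ be $t$-regular with $t\ge N^{-C}$, nonresonant, and flat on $[-t/2,t/2]$. Let $\iota$ be a matching. There is a periodic $W=O^*(\eta)$, with the same periods as $V_N$ except in $x_{n+1}$, such that $H_{V_N+W}$ has no spectrum in $[-\eta^2,\eta^2]$ for any $\omega\in\Omega$.*

*Proof.* Choose $\tilde\theta_a\in2\pi\mathbb Q$ within $e^{-N}$ of $\theta_a$, with $\tilde\theta_{-a}=-\tilde\theta_a$. The *window* of $a$ is the arc $\theta=\tilde\theta_a+\xi$, $|\xi|\le r$, on the circle of $a$.

Choose one $a$ from each set $\{\pm a,\pm\iota a\}$, and put $q_a=\tilde\theta_a-\tilde\theta_{\iota a}$. Let $W$ be the sum, over these $a$, of the potentials equal to $2\eta\cos(q_al)$ at $y_a+lpe_{n+1}$, $l\in\mathbb Z$, repeated periodically in the other directions.

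Fix $\phi$ and $\omega$. On $L^2(\mathbb T_\theta;\mathbb C^\Lambda)$ the perturbed operator is
$$\widehat H=H(\phi,k)+\eta\sum_a1_{y_a}(T_{q_a}+T_{-q_a}),$$
where $T_q$ is translation in $\theta$.

Consider $\theta_b-\theta_c-\theta_a+\theta_{\iota a}$, and collect terms using $\theta_{-a}=-\theta_a$. The result is one of the combinations $\Gamma$, unless $(b,c)=(a,\iota a)$ or $(-\iota a,-a)$. By nonresonance, the perturbation therefore connects only matched windows, and it preserves $\xi$ between them.

Restrict the periodic extension of $u_a$ to a period cell bounded by the cuts given by flatness. This gives a unit vector $w_a$ on $X$, supported within distance $O(N)$ of the origin, with $\|H_{V_N}(k)w_a\|=O(r)$ throughout the window. Define
$$u_a^\phi(x)=\sum_{l\in\mathbb Z^n}e^{-il\cdot\phi}w_a(x+Nl).$$
Then $|u_a^\phi|=|u_a|$. Both $H(\phi,k)u_a^\phi$ and its first $\phi$-derivatives are $O(r)$.

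By (F), in the window $H(\phi,k)$ has exactly one eigenvalue $\lambda_a$ in $[-t/8,t/8]$. Let $\psi_a$ be the normalized projection of $u_a^\phi$ onto its eigenspace. The reduced resolvent and its derivatives are $O^*(1)$, so
$$\lambda_a=v_a\xi+O^*(r^2),\qquad\|\psi_a-u_a^\phi\|_{C^1_\phi}=O^*(r).\tag{5.3}$$

Let $Q$ project onto $\psi_a$ in each window, and let it vanish outside the windows. By (5.1) and (F), the block $Q^\perp\widehat HQ^\perp$ has inverse $O^*(1/r)$. The off-diagonal blocks are $O^*(\eta)$.

The block $Q\widehat HQ$ is the direct integral, over matched pairs and $|\xi|\le r$, of
$$\begin{pmatrix}v_a\xi&\eta\beta_a\\ \eta\bar\beta_a&v_{\iota a}\xi\end{pmatrix}+O^*(\eta^{4/3}),\qquad\beta_a=\overline{u_a^\phi(y_a)}\,u_{\iota a}^\phi(y_a).\tag{5.4}$$
Since $v_av_{\iota a}<0$, the displayed matrix has smallest singular value at least
$$N^{-C}(|\xi|+\eta|\beta_a|)\ge\eta e^{-C'\sqrt N}.$$
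The Schur correction is $O^*(\eta^2/r)=O^*(\eta^{4/3})$, which is negligible. Hence $\|\widehat H^{-1}\|\le\eta^{-1}e^{C''\sqrt N}<\eta^{-2}$. ∎

**Corollary 5.3.** *Let $n=d-1$. Suppose $V_N$ takes values in a fixed finite set and has walls for all $\theta\in\mathbb T$. For every $\varepsilon>0$ and all large $N$, some periodic potential within $\varepsilon$ of $V_N$ has no spectrum in $[-\eta^2,\eta^2]$.*

*Proof.* Make $V_N$ nondegenerate without destroying its walls. Apply Lemma 5.1, and then Proposition 5.2 with $\iota a=-a$. ∎

## 6. Opening a gap with two periodic directions

**Proposition 6.1.** *Every periodic potential on $\mathbb Z^2$ has arbitrarily small gapped periodic perturbations.*

*Proof.* Fix a period in $x_2$. By Lemma 4.1 and compactness, there are nearby periodic potentials $U_1,\dots,U_m$ and $\delta>0$ such that, at each twist $\theta$, one of them has no spectrum in $[-\delta,\delta]$. Their laminates have walls, namely the middles of the layers. Apply Corollary 5.3. ∎

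**Proposition 6.2.** *Let $M$ be a potential on $\mathbb Z^3$ that is periodic in $x_2,x_3$ and equals a gapped periodic potential $U_\pm$ when $\pm x_1$ is large. Then $M$ can be gapped by an arbitrarily small perturbation that is periodic in $x_2,x_3$ and supported in a slab $|x_1|\le R$.*

*Proof.* Let $p$ be a common period. Let $M'$ equal $U_+$ for $x_1<0$ and $U_-$ for $x_1\ge0$.

Give $x_3$ a twist $\theta$. The Bloch fibres of $H_M$ and $H_{M'}$ in $x_2$ are Fredholm. Their spectral flows do not depend on $\theta$, and they vanish at $\theta=0$ by conjugation. Lemma 4.1(b) and compactness give small slab-supported perturbations $M_j$ of $M$ and $M_j'$ of $M'$, $1\le j\le m$, such that at each $\theta$ both are gapped for some $j$.

Let $N=mL$, where $L$ is a multiple of $2p$ and of all the $x_2$-periods. On $(j-1)L\le x_2<jL$, put
$$V_N=\begin{cases}M_j,&|x_1|\le N/4,\\ M_j'(\,\cdot-\tfrac N2e_1),&N/4<x_1<3N/4.\end{cases}$$
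Extend $N$-periodically in $x_1,x_2$. This sequence has the walls $x_1=\lfloor N/4\rfloor$ and $x_2=(j-\frac12)L$. Corollary 5.3 gives a small perturbation $\tilde V$ with no spectrum in $[-\eta^2,\eta^2]$. We take it much smaller than the gaps of $U_\pm$.

Let $\tilde M=\tilde V$ for $|x_1|\le N/4$ and $\tilde M=M$ elsewhere. If $\tilde M$ were not gapped, one of its fibres would have a unit null vector. By Lemma 2.1, this vector is $O(e^{-cN})$ near $|x_1|=N/4$. Cut it there into three pieces. Each is annihilated, up to $O(e^{-cN})$, by an operator whose inverse has norm at most $\eta^{-2}$. So all three have norm $o(1)$, a contradiction. ∎

## 7. From finitely many parameters to all parameters

We consider two situations, each with a compact parameter space $\Theta$.

- **(I)** Here $n=d$, $X=\mathbb Z^d$, and $\Theta$ is an interval of energies. A periodic $U$ is *admissible at $E$* if $H_U-E$ is gapped.
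- **(II)** Here $d=3$, $n=2$, $Y$ is one cycle, and $\Theta=\mathbb T$ is its twist. A periodic $U$ is *admissible* at a twist if its operator is gapped and has Chern number zero.

In both cases admissibility is an open condition on the parameter.

**Proposition 7.1.** *Let $V$ have period $p$ in $x_1,\dots,x_n$. Suppose that for any $n$ points of $\Theta$, some periodic $U$ with $\|U-V\|<\varepsilon/2$ is admissible at all of them. Then, for large multiples $N$ of $p$, there are $V_N$ with $\|V_N-V\|<\varepsilon$ that take values in a fixed finite set and have walls for all parameters.*

*Proof.* We construct finite covers of $\Theta$ by compact sets $\Theta_a$. With each cover comes a subdivision of $\mathbb R/\mathbb Z$ into open intervals $J_a$, with the same indices and with 0 as an endpoint. Products of intervals and endpoints are the *faces* of a periodic cubical subdivision of $\mathbb R^n$. A face *sees* $a$ if $J_a$ is one of its factors. We dilate this subdivision by $N$ and round the endpoints to integers.

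The potential $V_N$ will be a sum of terms attached to faces. The term of a face $F$ comes, up to translation, from a finite list independent of $N$. It is periodic along $F$ and supported within bounded distance of the plane of $F$. In the directions of $F$ it is cut off to the corresponding half-open intervals.

The *model* of $F$ is obtained by keeping the terms of the faces whose closures contain $F$, and extending those faces to infinity. It is periodic along $F$. It agrees with $V_N$ on the open star of $F$, except within bounded distance of the boundary of the star. Up to translation only finitely many models occur, since they depend on $N$ only through residues modulo a common period.

We achieve the following by descending induction on $j$.

> $(I_j)$ Every model of a face of dimension at least $j$ that sees $a$ is gapped throughout $\Theta_a$. For $n$-dimensional faces it is admissible there.

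For $j=n$, apply the Lebesgue number lemma to $\Theta^n$. For a sufficiently fine cover, each tuple $(a_1,\dots,a_n)$ has a single $U$ that is admissible on $\Theta_{a_1}\cup\dots\cup\Theta_{a_n}$. Put this $U$ on the corresponding box in $[0,N)^n$, and extend periodically. Since $p\mid N$, the result is within $\varepsilon/2$ of $V$.

Assume $(I_{j+1})$, with $j\ge1$. Let $F$ be a $j$-dimensional face seeing $a_1,\dots,a_j$, let $M$ be one of its models, and choose a parameter in each $\Theta_{a_i}$.

Every face with $F$ in its boundary sees all the $a_i$. So, far from the plane of $F$, the potential $M$ agrees on large balls with models that are gapped at the chosen parameters. A partition of unity shows that its fibres along $F$ are Fredholm at these parameters.

We can gap $M$ at all the chosen parameters by an arbitrarily small perturbation of the permitted form:

- In (I) with $j=1$, use Lemma 4.1(a).
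- In (I) with $j=2$ and $d=3$, use Proposition 6.2 twice, taking the second perturbation small enough to preserve the first gap.
- In (II) with $j=1$, use Lemma 4.1(b). The fibres are finite-rank perturbations of direct sums of two half-plane fibres. Both Chern numbers vanish, so the spectral flow is zero by the bulk–edge correspondence.

Each perturbation works for an open set of $j$-tuples. We can therefore cover each $\Theta_a$ by finitely many compact subsets $\Theta_{a'}$ so that, for every model, one perturbation works on each product $\Theta_{a_1'}\times\dots\times\Theta_{a_j'}$.

Subdivide the $J_a$ accordingly. On each new $j$-face contained in an old $j$-face, add the corresponding perturbation. Every other new face of dimension at least $j$ lies in an old face of dimension greater than $j$, and has the same model as that face. This proves $(I_j)$. Boundedly many terms overlap at any site, so we can keep $\|V_N-V\|<\varepsilon$.

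Finally, assume $(I_1)$ and take a parameter in $\Theta_a$. Let $s$ be the dilated midpoint of $J_a$. The hyperplanes $x_i=s$ meet only faces that see $a$, and the open stars of these faces cover them. By the Lebesgue number lemma, $V_N$ agrees with one of their models on the ball of radius $cN$ about each of their sites. The gaps are uniform by finiteness and compactness. So these hyperplanes are walls. ∎

## 8. Dimension three

Let $H_U(\omega)$ be the two-dimensional operator obtained by giving $x_3$ period $p$ and twist $\omega$. If it is gapped, write $\operatorname{Ch}(\omega)$ for its Chern number. Conjugation gives $\operatorname{Ch}(-\omega)=-\operatorname{Ch}(\omega)$.

**Proposition 8.1.** *Let $V$ be $p\mathbb Z^3$-periodic, and suppose no periodic potential within $\varepsilon$ of $V$ is gapped. After possibly exchanging $x_2$ and $x_3$, there is an integer $P$ with the following property.*

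*For any two cosets $Z_1,Z_2$ of $\frac{2\pi}P\mathbb Z$ in $\mathbb T$, there is a periodic $U$ with $x_3$-period $p$ and $\|U-V\|<\varepsilon$ such that $H_U(\omega)$ is gapped on $Z_1\cup Z_2$ and*
$$\sum_{\omega\in Z_i}\operatorname{Ch}(\omega)=0\qquad(i=1,2).$$

*Proof.* We find an interval of $\omega$ on which the Chern number can be adjusted through the matching.

**Step 1: the layers and $P$.** Let $\mathcal B$ be the set of periodic $U$ with period $p$ in $x_2,x_3$ and $\|U-V\|<\varepsilon/2$. For $k\in\mathbb T^2$, let $\mathcal N_U(E,k)$ be the integrated density of states, per unit length in $x_1$, of the operator twisted by $k$. It is continuous, because $\det(H(\phi,k)-E)$ is a trigonometric polynomial in $\phi$ with unimodular leading coefficient.

For some $U\in\mathcal B$, the function $\mathcal N_U(0,\cdot)$ is nonconstant. Otherwise, constant shifts show that $\mathcal N_U(E,\cdot)$ is constant for all small $E$. By Lemma 4.1, some $U\in\mathcal B$ is gapped at $k=0$. It would then be gapped at every $k$, contrary to assumption.

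By Lemma 4.1 and compactness, choose $U_1,\dots,U_m\in\mathcal B$ and $0<\delta<\varepsilon/4$ so that, at each $k$, some $U_j$ has no spectrum in $[-4\delta,4\delta]$. Adding one more potential if necessary, we may assume that $\mathcal N=\sum_j\mathcal N_{U_j}$ is nonconstant in $k$ at $E=0$.

After possibly exchanging coordinates and decreasing $\delta$, there are $\theta',\theta''$ and an open interval $\Omega_0$ with
$$\mathcal N(-\delta,\theta',\omega)>\mathcal N(\delta,\theta'',\omega)+\delta\qquad(\omega\in\Omega_0).\tag{8.1}$$
Choose $P$ so large that every coset meets $\Omega_0$. Given $Z_1,Z_2$, put $\Omega=\pm Z_1\cup\pm Z_2$.

**Step 2: the cell and the ring.** Form the laminate of the $U_j$, and put
$$N_0=mL,\qquad K=L^3,\qquad N=KN_0.$$
All later perturbations have total size less than $\delta$.

Make the laminate nondegenerate and $t$-regular with period $N_0$, where $L^{-C}\le t\le N^{-2}$. Call this the *cell*. It has $O(L)$ Fermi points.

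By interlacing, the Bloch matrix of the laminate has $L\mathcal N(E,k)+O(1)$ eigenvalues below $E$. So (8.1) shows that the cell has Fermi points on every circle with $\omega\in\Omega_0\cap\Omega$.

Now regard the cell as $N$-periodic, and apply Lemma 5.1 with $\rho=t^5$. Call the result the *ring*. It is nonresonant and $t_1$-regular, with $t_1\ge N^{-C}$.

We claim that the ring is flat on $[-t_1/2,t_1/2]$. Given $k$, choose a layer $j$ as in Step 1. The same layer serves for all nearby $k$. Put $s_j=(j-\frac12)L$, and define the *cavities*
$$C_i=\{s_j+iN_0\le x_1<s_j+(i+1)N_0\}.$$
Let $u$ be a unit eigenvector of $H(\phi,k)$ with eigenvalue $|E|\le t_1/2$, and let $b_i=\|1_{C_i}u\|$ for $i\in\mathbb Z/K$. Lemma 2.1 gives
$$\|(H-E)1_{C_i}u\|\le\kappa(b_{i-1}+b_i+b_{i+1}),\qquad\kappa=e^{-cL}.$$

If $b_i>\sqrt\kappa\max(b_{i-1},b_{i+1})$, then $1_{C_i}u/b_i$ is an approximate eigenvector with error at most $3\sqrt\kappa$. After multiplication by a unimodular function, it is one for $\phi=0$. Two such indices would give two eigenvalues in $[-t_1,t_1]$. So the only such index is the index $i_0$ of the maximum, and
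$$b_i\le\kappa^{\operatorname{dist}(i,i_0)/2}.\tag{8.2}$$
Opposite $i_0$ this is $O(e^{-cN})$, which proves the claim.

**Step 3: the Fermi points of the ring.** For a Fermi point $\alpha$ of the cell, let $f_{\alpha,i}$ be the restriction of its periodic null solution to $C_i$. These $K$ vectors are orthonormal, and they are null vectors up to $O(e^{-cL})$. On their span, the matrix of $\partial_\theta H$ at $\alpha$ is $v_\alpha I$.

Before the last perturbation, the ring matrix at $\phi=0$ is a direct sum of $K$ cell matrices. Apply (F) and (5.1) to the cell. They show that every Fermi point of the ring lies within $O(t^4)$ of some $\alpha$.

They also show that, for $|\theta-\theta_\alpha|\le t^3$, the ring has exactly $K$ eigenvalues in $[-t/2,t/2]$. Their spectral subspace is $O(t^2)$-close to the span of the $f_{\alpha,i}$. These eigenvalues are $O(t^5)$ at $\theta_\alpha$ and have slopes $v_\alpha+O(t^2)$. So there are exactly $K$ Fermi points near $\alpha$.

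By (8.2), each of their null vectors equals $f_{\alpha,i}+O(t^2)$, up to a phase, for some $i$. Different Fermi points have different $i$. Indeed, their null vectors $u,u'$ satisfy
$$0=\Big\langle u,\frac{H(\theta)-H(\tilde\theta)}{\theta-\tilde\theta}u'\Big\rangle=\langle u,\partial_\theta H(\theta_\alpha)u'\rangle+O(t^3),$$
where $\theta,\tilde\theta$ are the two points. For equal $i$, the right side would have modulus $|v_\alpha|+O(t^2)>0$.

Thus the Fermi points of the ring are labelled by pairs $(\alpha,i)$, $i\in\mathbb Z/K$. For $i\in\mathbb Z$, let $w_{\alpha,i}$ be the cut-off null solution from Proposition 5.2, cut opposite its main cavity and concentrated in $C_i$. Then $w_{\alpha,i+K}$ is the translate of $w_{\alpha,i}$ by $Ne_1$.

**Step 4: the matchings.** From each pair of distinct circles $\pm\omega$, choose one. Pair its cell Fermi points as $\alpha\leftrightarrow\alpha'$, with $v_\alpha>0>v_{\alpha'}$. Given integers $h_\alpha=O(L)$, match
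$$(\alpha,i)\longleftrightarrow(\alpha',i+h_\alpha).$$
Use the reflected matching on the opposite circle.

We check (5.2). The vector $w_{\alpha,i}$ has modulus at least $1/N$ at some site of $C_i$. The transfer matrices in $x_1$ and their inverses are bounded. So on the box $B_\ell$ around that site, $w_{\alpha',i+h_\alpha}$ has maximum at least $e^{-CL^2}$. Since $L^2=O(\sqrt N)$, Lemma 3.1(B) gives the required site in this box.

Proposition 5.2 now gives a potential $U$ that is gapped for all $\omega\in\Omega$. For $0\le i<K$ we use the vectors $w_{\alpha,i}$ and $w_{\alpha',i+h_\alpha}$ in that proposition. Both are nonzero at the chosen site of $X$, so $\beta_a$ in (5.4) does not depend on $\phi$. By a choice of phase, $\beta_a>0$.

**Step 5: the Chern number.** Fix one of the chosen circles. For a smooth projection $\Pi$, put
$$\mathcal R(\Pi)=i\operatorname{tr}\Pi[\partial_\theta\Pi,\partial_\phi\Pi].$$
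The Chern number is the integral of $\mathcal R/2\pi$, and $\mathcal R$ is additive over orthogonal sums. For the projection onto a unit vector $\psi$,
$$\mathcal R=\partial_\theta\, i\langle\psi,\partial_\phi\psi\rangle-\partial_\phi\, i\langle\psi,\partial_\theta\psi\rangle.$$

Let $\chi$ be smooth, with $0\le\chi\le1$, supported in $(-r,r)$, and equal to 1 on $[-r/2,r/2]$. Let $W^\flat$ be the operator that couples $\psi_a$ to $\psi_{\iota a}$, at equal $\xi$, with coefficient $\eta\beta_a\chi(\xi)$, and has no other entries.

The proof of Proposition 5.2 applies along the segment from $W$ to $W^\flat$, because the diagonal in (5.4) dominates wherever $\chi\ne1$. All frequencies are rational multiples of $2\pi$, so this is a homotopy of smooth invertible families of finite matrices over the Brillouin torus. We may therefore compute with $W^\flat$.

Outside the windows, the negative projection is that of $H(\phi,k)$. Call it $\Pi_-$, and let $\Phi$ be the integral of $\mathcal R(\Pi_-)/2\pi$ over this region. The number $\Phi$ does not depend on the matching.

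Inside the windows, the bands below $\lambda_a$ contribute $O^*(r)$. Each matched pair with $v_a>0$ contributes one more negative eigenvector,
$$\psi=\cos\sigma\;\psi_a\oplus(-\sin\sigma)\,\psi_{\iota a}.$$
Here $\sigma(\phi,\xi)\in[0,\pi/2]$ is smooth and periodic in $\phi$. It equals 0 at $\xi=-r$ and $\pi/2$ at $\xi=r$.

A direct calculation gives
$$i\langle u_a^\phi,\partial_\phi u_a^\phi\rangle=\mu(w_a),\qquad\mu(w):=\sum_x\lfloor x_1/N\rfloor\,|w(x)|^2.$$
Stokes' formula and (5.3) therefore yield
$$\operatorname{Ch}(\omega)=\Phi+\sum_{\alpha:\,v_\alpha>0}\ \sum_{i=0}^{K-1}\big(\mu(w_{\alpha',i+h_\alpha})-\mu(w_{\alpha,i})\big)+o(1).$$
By Step 3, $\sum_{i=0}^{K-1}\mu(w_{\alpha,i})=O(1)$ and $\mu(w_{\alpha,i+K})=\mu(w_{\alpha,i})+1$ for every cell Fermi point. Hence
$$\operatorname{Ch}(\omega)=\Phi+\Phi'+\sum_\alpha h_\alpha+o(1),\tag{8.3}$$
where $\Phi'=O(L)$ does not depend on the $h_\alpha$.

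**Step 6: $\Phi=O(L)$.** Divide the circle into boundedly many arcs, each served by one layer $j$. On such an arc, move the twist $\phi$ to the cut $s_j$. This changes $\mathcal R(\Pi_-)$ by $\pm\partial_\theta\operatorname{tr}(1_D\Pi_-)$, where $D=\{0\le x_1<s_j\}$.

Integrate this change over the arc with the windows removed. The result has modulus at most
$$2|D|+\sum_a\big(\|1_Du_a\|^2+O^*(r)\big),$$
which is $O(L)$ by Step 3.

In the new gauge, $A=\partial_\phi H$ is supported at the cut and has trace norm $O(1)$. Put $A'=\partial_\theta H$. In an eigenbasis,
$$|\mathcal R(\Pi_-)|\le2\Big|\sum_{\lambda_i<0<\lambda_l}\frac{A_{il}A'_{li}}{(\lambda_l-\lambda_i)^2}\Big|.$$
By regularity and (F), all denominators are at least $N^{-C}$. By Lemma 2.1, the terms involving an eigenvalue in $[-\delta,\delta]$ therefore total $O^*(e^{-cL})=o(1)$. The remaining terms sum to
$$\int_0^\infty s\operatorname{tr}\big(e^{sH}1_{H<-\delta}\,A\,e^{-sH}1_{H>\delta}\,A'\big)\,ds=O(\delta^{-2}).$$
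Thus $\Phi=O(L)$.

**Step 7: conclusion.** Chern numbers are integers, so (8.3) gives
$$\operatorname{Ch}(\omega)=c_\omega+\sum_\alpha h_\alpha.$$
The sum is over the pairs on that circle, and the integer $c_\omega=O(L)$ is independent of all the shifts.

If a coset satisfies $Z=-Z$, its total Chern number vanishes by symmetry. From each remaining pair $Z,-Z$ in $\Omega$, select one coset, and use its circles in Step 4. It contains a point of $\Omega_0$, whose circle has at least one pair $\alpha,\alpha'$. For this pair set
$$h_\alpha=-\sum_{\omega\in Z}c_\omega,$$
which is $O(L)$ because $P$ is fixed. Set all other shifts to zero. The totals over $Z$ and $-Z$ then vanish. ∎

**Proposition 8.2.** *Every periodic potential on $\mathbb Z^3$ has arbitrarily small gapped periodic perturbations.*

*Proof.* Suppose there is none within $3\varepsilon$ of $V$, and take $P$ from Proposition 8.1. Give $x_3$ the period $Pp$. For a potential of $x_3$-period $p$, the operator at twist $\varpi$ is then $\bigoplus_{P\omega=\varpi}H_U(\omega)$.

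So Proposition 8.1 verifies the hypothesis of Proposition 7.1 in situation (II). We obtain a sequence within $2\varepsilon$ of $V$ that has walls for every $\varpi$. Corollary 5.3, with $n=2$, gives a gapped periodic potential within $3\varepsilon$ of $V$, a contradiction. ∎

## 9. Proofs of the theorems

*Proof of Theorem 1.* Let $\Theta$ be a compact interval containing the spectra of all potentials within $\varepsilon$ of $V$. Given $d$ energies, apply Proposition 6.1 or 8.2 to each in turn, with each perturbation small enough to preserve the earlier gaps. This verifies the hypothesis of Proposition 7.1 in situation (I). We obtain $V_N$ within $\varepsilon/2$ of $V$, with walls for every energy in $\Theta$.

Apply Minami's estimate with $\rho=1/N$ to $O(1/\tau)$ overlapping intervals of length $2\tau$, where $\tau=cN^{-2d-2}$. It gives a perturbation $V'$ of $V_N$ for which the $N^d$ eigenvalues at $\phi=0$ are at least $\tau$ apart.

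The walls survive this perturbation. So each Bloch eigenvalue varies by $O(e^{-cN})$ with $\phi$. The bands are therefore disjoint and, after decreasing $c$, have length at most $e^{-cN}$. ∎

*Proof of Theorem 2.* For $l\ge1$, consider the $V\in\mathcal L$ whose spectrum is covered by at most $s^{-1/l}$ open intervals of length $s$, for some $s<1/l$. This set is open, and Theorem 1 shows that it is dense. On the intersection over $l$, the spectrum has lower box dimension zero.

The value of the integrated density of states in a gap is stable under small uniform perturbations. By periodic approximation, every such value has the form $m/N_j^d$. Having a gap with a given value is an open condition. It is dense by Theorem 1, applied with $N=N_i$ for large $i$. This proves (2).

The potentials without eigenvalues form a $G_\delta$ set, by Simon [S]. This set contains all periodic potentials, since $\det(H(\phi)-E)$ never vanishes identically in $\phi$. So generically there are no eigenvalues, and in particular the spectrum has no isolated points. Together with zero measure, this proves (1) and (3). ∎
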